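\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}\newcommand{\CB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}\newcommand{\CO}{\mathcal O}
\newcommand{\CT}{\mathcal T}\newcommand{\CV}{\mathcal V}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\fg}{\mathfrak g}\newcommand{\ft}{\mathfrak t}
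\newcommand{\ff}{\mathfrak f}\newcommand{\fm}{\mathfrak m}
\newcommand{\Gr}{\operatorname{Gr}}\newcommand{\eu}{\operatorname{eu}}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\pr}{\operatorname{pr}}
\newcommand{\sk}{\mathsf k}\newcommand{\sx}{\mathsf x}
\newcommand{\one}{\mathbf 1}

\begin{document}

\begin{abstract}
The quantized Coulomb branch $\CA$ of a reductive group $G$ and a representation $N$ contains the commutative algebra of invariant polynomials. For every pair $(G,N)$ we deform this algebra to a maximal commutative subalgebra $\CB\subset\CA[[q]]$, using stable maps to the Beilinson--Drinfeld Grassmannian. We prove that the spectrum of its quadratic Hamiltonians is given by the Nekrasov--Shatashvili limit of the instanton partition function, defined by means of graph spaces. In this sense $\CB$ is the quantum Seiberg--Witten integrable system of an arbitrary gauge theory of cotangent type. For Dynkin quivers we recover the Bethe subalgebras of Yangians and, in type $A$, of antidominantly shifted Yangians. For the adjoint representation we recover the elliptic Calogero--Moser system. For asymptotically free theories with fundamental matter, including those with exceptional gauge groups, the series in $q$ terminate and give algebraic integrable systems.
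\end{abstract}

\title{Bethe subalgebras in quantized Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Bethe subalgebras and Coulomb branches}
The Yangian of a simple Lie algebra contains commutative subalgebras $B(C)$ generated by transfer matrices. Here $C$ runs over a maximal torus, and the family deforms the Cartan subalgebra of the Yangian \cite{IR}. For $\mathfrak{gl}_n$ it was extended to antidominantly shifted Yangians by Frassek, Pestun and Tsymbaliuk, and studied by Krylov and Rybnikov \cite{FPT,KR}. In \cite[Section 1.3]{KR} the latter authors propose to investigate its images $B^\lambda_\mu(C)$ in truncated shifted Yangians. These truncations are quantized Coulomb branches of quiver gauge theories \cite{BFN2}. The algebra $B^\lambda_\mu(C)$ is expected to be the quantum Seiberg--Witten integrable system of the four-dimensional theory with the same quiver \cite{NPS}.

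Braverman, Finkelberg and Nakajima \cite{BFN1} define a quantized Coulomb branch $\CA=\CA(G,N)$ for any connected reductive group $G$ and any representation $N$. It always has a Cartan subalgebra $\CH$, formed by the invariant polynomials on $\fg=\operatorname{Lie}G$. Physics predicts that the four-dimensional theory with matter $N\oplus N^*$ is governed by an integrable system \cite{DW}, whose classical and quantum spectra are computed by counting instantons \cite{Nek,NS}. The known systems were found one family at a time, from an $R$-matrix, a Lax pair or a Hitchin system. A general pair $(G,N)$ comes with none of these.

\medskip
\noindent\textbf{Question}: does every quantized Coulomb branch have a Bethe subalgebra, that is, a commutative deformation of $\CH$ whose spectrum is computed by instantons?
\medskip

We give a positive answer over formal power series in the instanton parameters, by a single construction that applies to all $(G,N)$.

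\subsection{Main results of the paper}

\subsubsection{General situation}
Let $I$ index the simple ideals of $\fg$, and take variables $q_i$, $i\in I$. Let $\CM_{n,d}$ be the stack of stable $G$-bundles $\CE$ of instanton number $d\in\BZ_{\geqslant0}^I$ on $\BA^1\times\Sigma$, trivialized along $\BA^1\times s_1$. Here $(\Sigma,s_1,\dots,s_n)$ is a variable nodal curve of genus zero; see Definition \ref{def_M}. This stack is smooth and carries a vector bundle $\CV$ of zero modes of $N$. For $f\in\CH$, let $f_{(k)}$ be the corresponding characteristic class of the fiber of $\CE$ at $(0,s_k)$. We define a series of difference operators $\hat f$ by equivariant integration:
\begin{equation}\label{intro_def}
\hat f(g)=\sum_d q^d\int_{\CM_{3,d}}g_{(2)}\,f_{(3)}\,\eu(\CV),\qquad g\in\CH .
\end{equation}

\begin{thmx}\label{thm_A}
For every $(G,N)$ the operators $\hat f$, $f\in\CH[[q]]$, belong to $\CA[[q]]$. They form a maximal commutative subalgebra $\CB$ of $\CA[[q]]$, which reduces to $\CH$ at $q=0$.
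\end{thmx}

Commutativity is the associativity relation of Gromov--Witten theory. The main point is that the integrals lie in $\CA$, although $\CM_{3,d}$ is not compact. We obtain the necessary divisibility from a trivial quotient of $\CV$. We exclude poles at $\hbar=0$ by replacing $\BA^1$ with $\BP^1$ and showing that instantons at infinity contribute nothing.

Let $p_i\in\CH$ be the normalized quadratic Casimir function of the $i$th simple ideal. Let $Z$ be the instanton partition function of $(G,N)$, with rotation parameters $-\hbar$ and $\epsilon$ (Definition \ref{def_Z}).

\begin{thmx}\label{thm_B}
For every $(G,N)$ the coefficients of $\CF=\epsilon\hbar\log Z$ are regular at $\epsilon=\hbar=0$. There is a series of difference operators $U=1+O(q)$ such that $U\CB U^{-1}$ consists of functions, and
\[
U\hat p_iU^{-1}=p_i+q_i\frac{\partial\CF}{\partial q_i}\Big|_{\epsilon=0}.
\]
Conjugation by $U$ has a limit at $\hbar=0$. This limit is a formal canonical transformation that takes the classical Hamiltonians to the functions $p_i+q_i\,\partial\CF/\partial q_i|_{\epsilon=\hbar=0}$ of the action variables.
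\end{thmx}

The displayed formula is the Nekrasov--Shatashvili correspondence. The last assertion is Nekrasov's conjecture, in the form of the Matone relation.

\subsubsection{Particular theories}
The next result identifies $\CB$ in two basic cases (see Theorems \ref{thm_quiver} and \ref{thm_CM}).

\begin{thmx}\label{thm_C}
$(a)$ Let $(G,N)$ be the theory of an $ADE$ quiver with coweights $\lambda,\mu$ and all dimensions $v_i\geqslant2$. Assume that $\mu=0$, or that the quiver has type $A$ and $\mu$ is antidominant. Then $\CB$ is the completion of $B^\lambda_\mu(C)$, after an invertible formal change of variables $C=C(q)$.

$(b)$ If $\fg$ is simple and $N=\fg$, then the quadratic element of $\CB$ is the Hamiltonian of the twisted elliptic Calogero--Moser system.
\end{thmx}

Part $(a)$ is a rigidity statement. We show that commuting quadratic deformations of the $p_i$ have only one modulus for each vertex of the quiver.

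Let $\kappa_i(N)$ be the Dynkin index of $N$, normalized by $\kappa_i(\fg)=2h_i^\vee$. The theory is called \emph{asymptotically free} if $\kappa_i(N)<2h_i^\vee$ for all $i$. By a \emph{basic} representation we mean the standard representation of a simple classical Lie algebra, the representation of dimension $7$, $26$, $27$, $56$ of $G_2$, $F_4$, $E_6$, $E_7$, or the dual of one of these.

\begin{thmx}\label{thm_D}
Let $(G,N)$ be asymptotically free. Assume that it is an $ADE$ quiver theory, or that $\fg$ is simple and $N$ is a sum of basic representations. Then $\hat f$ is a polynomial in $q$ for every $f\in\CH$. For all numerical values of $q$ and of the masses, this gives a completely integrable system on the Coulomb branch together with its quantization.
\end{thmx}

For example, the explicit operator \eqref{explicit} is completely integrable for $E_6$ with one $\mathbf{27}$ and for $E_7$ with one $\mathbf{56}$.

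\subsection{Relation with instanton counting and quantum cohomology}
Nekrasov's conjecture was proved for unitary groups in \cite{NO,NY}, and for all groups without matter in \cite{Br,BE}. For $GL_n$ with adjoint matter see also \cite{Neg}. Quivers of finite and affine type are treated at the physical level of rigor in \cite{NPS}, and the system in Theorem \ref{thm_C}$(b)$ is the one predicted in \cite{DP}. For $N=0$ our system is the periodic Toda lattice, so the new content of the paper is the case $N\neq0$. We know of no earlier construction of the integrable system for general $N$.

Several ideas come from earlier work. Braverman \cite{Br} interpreted the partition function as a $J$-function of an affine flag variety; see also \cite{MM}. Quantum multiplication is expressed through a convolution algebra in \cite{BMO}, and through Bethe subalgebras in \cite{MO}. Descriptions of Coulomb branches close to Lemma \ref{criterion} appear in \cite{Te,CCL}. The use of a compact space to control poles goes back to \cite{Gi,NY}, and the proof of Theorem \ref{thm_CM} adapts the unbroken curve argument of \cite{OP}.

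Three things are not done here. We do not prove convergence in $q$ for general $(G,N)$. We do not compute the change of variables in Theorem \ref{thm_C}$(a)$. Finally, a partition function with matter depends on how the bundle of zero modes is extended to a partial compactification. Our extension exists for all $(G,N)$, and we do not compare it with the ADHM prescription available for classical groups.

\subsection{Structure of the paper}
Section \ref{sec_coulomb} recalls the realization of $\CA$ by difference operators. Section \ref{sec_moduli} introduces the stacks $\CM_{n,d}$. Theorems \ref{thm_A}, \ref{thm_B}, \ref{thm_C} and \ref{thm_D} are proved in Sections \ref{sec_bethe}, \ref{sec_spectrum}, \ref{sec_compare} and \ref{sec_free}, respectively. Appendix \ref{app} contains an inequality for the weights of basic representations.

\section{Quantized Coulomb branches as algebras of difference operators}\label{sec_coulomb}

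\subsection{Notation}
Let $G$ be a connected complex reductive group. Fix a Borel subgroup and a maximal torus $T$ in it. Let $W$ be the Weyl group, $\Lambda$ the cocharacter lattice, and $Q\subset\Lambda$ the coroot lattice. Let $F$ be a torus and $N$ a finite dimensional representation of $G\times F$. The letter $\alpha$ runs over all roots of $G$, and $\chi$ runs over the weights of $T\times F$ in $N$, with multiplicities. Set
\[
R=\BC[\ff][\hbar],\qquad \CH=R[\ft]^W,\qquad \CK=\operatorname{Frac}R[\ft].
\]
We write $a$ for the variable on $\ft$. Coordinates on $\ff$ are called masses. All linear functions have degree one. Let $\CH_0\subset\CH$ be the $R$-algebra of polynomials on $\fg/[\fg,\fg]$.

For a simple ideal $\fg_i$, let $\theta_i$ be its short dominant coroot. Let $(\,,)_i$ be the invariant form on $\fg_i$ with $(\theta_i,\theta_i)_i=2$, extended by zero to $\fg$. For $\nu\in\Lambda$ put
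\[
p_i=\tfrac12(a,a)_i,\qquad
y_{i,\nu}=\frac{p_i(a+\hbar\nu)-p_i(a)}{\hbar}=(a,\nu)_i+\tfrac\hbar2(\nu,\nu)_i .
\]
Dropping the index $i$ from $(\,,)_i$, $p_i$ or $y_{i,\nu}$ means summation over $I$. Put $n_\alpha=\frac12(\alpha^\vee,\alpha^\vee)$. For a representation $M$ define $\kappa(M)\in\BZ^I$ by $\operatorname{tr}_M(a^2)=\sum_i\kappa_i(M)(a,a)_i$ on $[\fg,\fg]$, and put
\[
b=\kappa(\fg)-\kappa(N).
\]
Finally, $\one_i$ is the standard basis of $\BZ^I$, $|d|=\sum_i d_i$, and $\fm$ is the ideal generated by the $q_i$.

\subsection{The algebra $\CA$}
Let $\cD=\bigoplus_{\nu\in\Lambda}\CK D^\nu$, with $D^\nu f(a)=f(a+\hbar\nu)D^\nu$. An element $x=\sum x_\nu D^\nu$ acts on functions by $x(f)=\sum x_\nu f(a+\hbar\nu)$. Its \emph{support} is the set of $\nu$ with $x_\nu\ne0$. A \emph{leading} coweight of $x$ is a maximal dominant element of the support. Put
\[
e_\nu=\prod_\chi\prod_{j=1}^{-\chi(\nu)}(\chi-j\hbar),\qquad
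t_\nu=\prod_\alpha\prod_{j=0}^{\alpha(\nu)-1}(\alpha+j\hbar).
\]
The second product is the Euler class of the tangent space at $z^\nu$ to the orbit $\Gr^\nu$ in the affine Grassmannian $\Gr$ of $G$.

We use the following properties of the quantized Coulomb branch $\CA=\CA(G,N)$ with flavor torus $F$ \cite[Sections 4--6]{BFN1}. In \cite{BFN1} the loop rotation also scales $N$ with weight $1/2$. We omit this scaling, which amounts to shifting a mass by $\hbar/2$.

\begin{Prop}[\cite{BFN1}]\label{bfn}
$(a)$ There are embeddings of $R$-algebras $\CH\subset\CA\subset\CA(G,0)\subset\cD$, compatible with restriction to subtori of $F$. Here $\CA(G,0)=H_*^{G\times F\times\BC^\times}(\Gr)$, and $x_\nu$ is the coefficient of $[z^\nu]$ in the fixed point expansion of $x$.

$(b)$ For $x\in\CA$ the support is $W$-invariant, and $x_\nu/e_\nu$ has poles only along the hyperplanes $\alpha+j\hbar=0$, $j\in\BZ$.

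$(c)$ If $\nu$ is a leading coweight of $x\in\CA$, then $x_\nu=\phi\,e_\nu/t_\nu$ with $\phi\in R[\ft]^{W_\nu}$. For dominant $\nu$, every nonzero $\phi\in R[\ft]^{W_\nu}$ arises from an element whose only leading coweight is $\nu$.
\end{Prop}

In particular $\CA\cap\CK=\CH$. We say that $x$ has degree $k$ if all $x_\nu$ are homogeneous of degree $k$. If such an $x\in\CA$ has a leading coweight $\nu\in Q$, then part $(c)$ gives
\begin{equation}\label{degree}
k-\Delta(\nu)=\deg\phi\geqslant0,\qquad
\Delta(\nu):=\tfrac12\sum_\chi|\chi(\nu)|-\tfrac12\sum_\alpha|\alpha(\nu)|.
\end{equation}

\begin{Lem}\label{criterion}
Assume that $F$ contains the dilations of $N$. Let $x\in\CA(G,0)[\hbar^{-1}]$. Suppose that each $x_\nu/e_\nu$ is polynomial in the masses and has no pole along $\hbar=0$. Then $x\in\CA$.
\end{Lem}

\begin{proof}
Let $\nu$ be a leading coweight. By Proposition \ref{bfn} for $N=0$, we have $t_\nu x_\nu\in R[\ft]^{W_\nu}[\hbar^{-1}]$. Every linear factor of $e_\nu$ involves a mass, so the hypotheses imply $t_\nu x_\nu/e_\nu\in R[\ft]^{W_\nu}$. Subtract the corresponding element of $\CA$ provided by Proposition \ref{bfn}$(c)$. The difference satisfies the same hypotheses, and we conclude by induction on the dominance order.
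\end{proof}

The same induction shows the following. If all coefficients of $x\in\CA$ vanish along the zero set of a linear form $\sk\in R$, then $x\in\sk\CA$.

\section{Stable maps to the Beilinson--Drinfeld Grassmannian}\label{sec_moduli}

\subsection{The moduli stacks}
Let $X=\BP^1$. The group $\BC^\times$ acts on $X$ so that the coordinate $z$ has weight $\hbar$. Let $\mathfrak M_n$ be the stack of prestable curves $(\Sigma,s_1,\dots,s_n)$ of genus zero, $n\geqslant1$.

Consider a $G$-bundle $\CE$ on $X\times\Sigma$, trivialized along $X\times s_1$. Call $z\in X$ a \emph{jumping point} if $\CE$ is nontrivial on $z\times\Sigma$. Suppose that there are finitely many jumping points. Since $H^1(\Sigma,\CO)=0$, the trivialization extends uniquely over their complement. Thus $\CE$ is the same as a map from $\Sigma$ to the product of the affine Grassmannians at the jumping points, sending $s_1$ to the base point.

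\begin{Def}\label{def_M}
The stack $\oM_{n,d}$ classifies the pairs $(\Sigma,\CE)$ as above for which this map is stable and $-\int_{X\times\Sigma}p_i(\CE)=d_i$ for all $i$. The open substack $\CM_{n,d}$ is the locus where $\infty$ is not a jumping point.
\end{Def}

Let $\pr\colon X\times\Sigma\to X$ be the projection, and let $\CE_M$ be the vector bundle associated with a representation $M$. The sheaf $\pr_*(\CE_M(-s_1))$ is torsion free and generically zero, so it vanishes. The sheaf $\CT_M=R^1\pr_*(\CE_M(-s_1))$ is supported at the jumping points. Hence $\CE_M(-s_1)$ has cohomology only in degree one. By the Riemann--Roch theorem, $\CT_M$ has length $\kappa(M)\cdot d$. Restriction to $s_1$ gives an exact sequence
\begin{equation}\label{seq}
0\to\pr_*\CE_M\to M\otimes\CO_X\to\CT_M .
\end{equation}
Note that $\pr_*\CE_M$ is a subsheaf of $\CE_M|_{X\times s}$ for every $s\in\Sigma$.

\begin{Prop}\label{moduli}
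Put $\ell=\kappa(\fg)\cdot d$. Then $\oM_{n,d}$ is a proper Deligne--Mumford stack, smooth of relative dimension $\ell$ over $\mathfrak M_n$. There is a morphism $\pi\colon\oM_{n,d}\to X^{(\ell)}$ to the symmetric power such that the support of $\pi(\CE)$ is the set of jumping points.
\end{Prop}

\begin{proof}
The stack of all bundles trivialized along $X\times s_1$ is algebraic and locally of finite type over $\mathfrak M_n$, and our conditions are open. The relative tangent and obstruction spaces are $H^1$ and $H^2$ of $\CE_\fg(-s_1)$. This proves smoothness and gives the dimension.

The complex $R\pr_*(\CE_\fg(-s_1))$ is perfect and generically acyclic along $X$. Its determinant divisor defines $\pi$. Suppose that it is acyclic at $z$. Then $H^1$ also vanishes on the component of $z\times\Sigma$ through $s_1$. The bundle is topologically trivial on this component, so it is trivial there by Grothendieck's theorem. Acyclicity then holds on each remaining branch, with its node in place of $s_1$. By induction, $z$ is not a jumping point.

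We therefore obtain stable maps to the fibers of the Beilinson--Drinfeld Grassmannian over $X^{(\ell)}$. Apply \eqref{seq} to a faithful $M$. Each bundle $\CE_M|_{X\times s}$ has degree zero and contains a subsheaf of $M\otimes\CO_X$ of colength at most $\kappa(M)\cdot d$. Since our stack is reduced, all these maps factor through one closed subscheme that is projective over $X^{(\ell)}$. Based stable maps of degree $d$ to its fibers form a proper Deligne--Mumford stack. Inside it, $\oM_{n,d}$ is the closed substack where the given point of $X^{(\ell)}$ equals $\pi(\CE)$.
\end{proof}

Let $\CV$ be the vector bundle of rank $\kappa(N)\cdot d$ on $\oM_{n,d}$ with fibers
\[
H^1\big(X\times\Sigma,\ \CE_{N^*}\otimes\omega_X(-s_1)\big)^*=\Gamma(X,\CT_{N^*}\otimes\omega_X)^* .
\]
For $f\in\CH$ let $f_{(k)}$ be the equivariant characteristic class of $\CE|_{(0,s_k)}$. Let $\psi$ be the first Chern class of the cotangent line at $s_1$.

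As always for stable maps, the forgetful morphism $\oM_{n+1,d}\to\oM_{n,d}$ is the universal curve. The classes $f_{(k)}$ with $k\leqslant n$ are compatible with pullback along it. So is $\CV$, because $R\pr_*\CE_{N^*}$ and $\CE_{N^*}|_{X\times s_1}$ are unchanged when a constant component is contracted.

On the universal curve we have the classes $c_i=-\int_Xp_i(\CE)$. The class $c_i$ has degree $d_i$ on the fibers and vanishes along $s_1$. Localization on $X$ gives
\begin{equation}\label{divisor}
\hbar c_i=p_i(\CE|_{z=0})-p_i(\CE|_{z=\infty}).
\end{equation}
Over $\CM_{n,d}$ the last term is $p_i(a)$.

\subsection{Integrals with values in $\cD$}
Let $\hat T=T\times F\times\BC^\times$ and $n\geqslant2$. The $\hat T$-fixed locus of $\CM_{n,d}$ lies in $\pi^{-1}(\ell\cdot0)$. Hence it is proper and consists of maps to $\Gr$. Let $\CM^\nu_{n,d}$ be its part where $s_2$ maps to $z^\nu$, and let $\CN$ be the normal bundle. For an equivariant class $\gamma$ we define
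\[
\langle\gamma\rangle_{n,d}=\sum_\nu\Big(\int_{\CM^\nu_{n,d}}\frac{\gamma\,\eu(\CV)}{\eu(\CN)}\Big)D^\nu\in\cD .
\]
The class $g_{(2)}$ restricts to $g(a+\hbar\nu)$ on $\CM^\nu_{n,d}$, so
$\langle\gamma\rangle_{n,d}(g)=\int_{\CM_{n,d}}g_{(2)}\gamma\eu(\CV)$.

Let $Q_d\subset Q$ be the set of sums of short coroots that use at most $d_i$ coroots of $\fg_i$ for each $i$.

\begin{Prop}\label{basic}
Let $x=\langle\gamma\rangle_{n,d}$, where $\gamma\in H^*_{G\times F\times\BC^\times}(\CM_{n,d})$.

$(a)$ The support of $x$ lies in $Q_d$.

$(b)$ Each $x_\nu/e_\nu$ is polynomial in the masses.

$(c)$ We have $x\in\CA(G,0)[\hbar^{-1}]$.
\end{Prop}

\begin{proof}
$(a)$ An irreducible $\hat T$-invariant curve in $\Gr$ joins $z^\nu$ to $z^{\nu+j\alpha^\vee}$, where $j\geqslant1$ and $\alpha$ is a root of some $\fg_i$. By \eqref{divisor} its degree is $jn_\alpha\one_i$. The coroot $\alpha^\vee$ is a sum of at most $n_\alpha$ short coroots. Apply this to the chain of components from $s_1$ to $s_2$.

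$(b)$ At a point of $\CM^\nu_{n,d}$, the kernel of the map $N^*[z]\to\Gamma(\CT_{N^*})$ from \eqref{seq} lies in $N^*[z]\cap z^\nu N^*[z]$. So this map is injective on the span of the vectors $z^j\xi$, where $\xi\in N^*$ has weight $-\chi$ and $0\leqslant j<-\chi(\nu)$. Multiplying by $dz$ and dualizing, we get a trivial quotient bundle of $\CV|_{\CM^\nu_{n,d}}$ with Euler class $e_\nu$. The class $\eu(\CN)$ does not involve the masses, because $F$ acts trivially on $\CM_{n,d}$.

$(c)$ The morphism $\pi\colon\CM_{n,d}\to\BA^\ell$ is proper, and the weights of $\BA^\ell$ are $-\hbar,\dots,-\ell\hbar$. Take the refined Gysin pullback of $\gamma\eu(\CV)\cap[\CM_{n,d}]$ to the fiber over zero, and push it forward to $\Gr$ by evaluation at $s_2$. We obtain an element of $\CA(G,0)$ whose fixed point expansion is $\ell!\,(-\hbar)^\ell x$.
\end{proof}

Let $\{1,\dots,n\}=J'\sqcup J''$ with $1\in J'$ and $2\in J''$. Let $\mathcal Z$ classify points of $\CM_{n,d}$ with a chosen node separating $J'$ from $J''$. It is smooth by Proposition \ref{moduli}. We write $[J'|J'']$ for the image of its fundamental class in $\CM_{n,d}$.

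\begin{Prop}\label{splitting}
Let $\gamma'$ be a function of $\psi$ and of classes $f_{(k)}$ with $k\in J'$. Let $\gamma''$ be a product of classes $f_{(k)}$ with $k\in J''$. Then
\[
\big\langle[J'|J'']\,\gamma'\gamma''\big\rangle_{n,d}
=\sum_{d'+d''=d}\langle\gamma'\rangle_{|J'|+1,d'}\ \langle\gamma''\rangle_{|J''|+1,d''}.
\]
The node plays the role of $s_2$ in the first factor and of $s_1$ in the second. Unstable terms are omitted.
\end{Prop}

\begin{proof}
Write $\Sigma=\Sigma'\cup\Sigma''$ with node $s$. The exact sequence
\[
0\to\CO_{\Sigma''}(-s)\to\CO_\Sigma(-s_1)\to\CO_{\Sigma'}(-s_1)\to0
\]
gives $\eu(\CV)=\eu(\CV')\eu(\CV'')$. Restriction to $\Sigma'$ maps the part of $\mathcal Z$ with degrees $(d',d'')$ to $\CM_{|J'|+1,d'}$. This morphism is smooth, since the obstructions on $\Sigma''$ vanish as before.

Over $\CM^\nu_{|J'|+1,d'}$ the bundle $\CE|_{X\times s}$ is the constant point $z^\nu$. It has a standard trivialization over $\BA^1$, in which $\hat T$ acts through $a+\hbar\nu$. A bundle on $X\times\Sigma''$ that does not jump at $\infty$ is determined by its restrictions to $\BA^1\times\Sigma''$ and $X\times s$. So over this locus our morphism is a trivial fibration with fiber $\CM_{|J''|+1,d''}$, on which $a$ is replaced by $a+\hbar\nu$. The localization formula now gives the product in $\cD$.
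\end{proof}

We will apply this to the standard relations $[13|24]=[14|23]$ for $n=4$ and $\psi=[1|23]$ for $n=3$. They hold equivariantly, since they are pulled back from $\mathfrak M_n$ along a smooth invariant morphism.

\section{The Bethe subalgebra $\CB\subset\CA[[q]]$}\label{sec_bethe}

\subsection{Definition and regularity}

\begin{Def}
For $f\in\CH$ we set $\hat f=\sum_dq^d\langle f_{(3)}\rangle_{3,d}$. We extend this map $q$-linearly to $\CH[[q]]$ and denote its image by $\CB$.
\end{Def}

This agrees with \eqref{intro_def}. The stack $\CM_{3,0}$ is a point, so $\hat f\equiv f$ modulo $\fm$. For homogeneous $f$, the coefficient of $q^d$ in $\hat f$ has degree $\deg f-b\cdot d$. Forgetting $s_3$, or $s_2$, gives $\hat1=1$, or $\hat f(1)=f$. For $f\in\CH_0$ the class $f_{(3)}$ is constant on the fixed locus, so $\hat f=f$. Finally, \eqref{divisor} gives
\begin{equation}\label{quadratic}
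\hat p_i=p_i+\hbar\sum_{d\ne0}d_i\,q^d\langle1\rangle_{2,d}.
\end{equation}

\begin{Lem}\label{regular}
The coefficients of $x=\langle f_{(3)}\rangle_{3,d}$ have no pole along $\hbar=0$.
\end{Lem}

\begin{proof}
Let $c$ be the restriction of $\sum_ic_i$ to the section $s_2$. We claim that for all $k\geqslant0$
\begin{equation}\label{compact}
\sum_\nu x_\nu\,y_\nu^k=\int_{\oM_{3,d}}c^kf_{(3)}\eu(\CV).
\end{equation}
The right side lies in $R[\ft]$, because $\oM_{3,d}$ is proper. The functions $y_\nu$, $\nu\in Q_d$, are pairwise distinct modulo $\hbar$. So the lemma follows from \eqref{compact} by inverting a Vandermonde matrix.

By localization, the right side of \eqref{compact} is a sum of contributions from the divisors $\ell'\cdot0+\ell''\cdot\infty$ in $X^{(\ell)}$. The contribution with $\ell''=0$ is the left side. Fix $\ell''>0$. Let $P$ be the variety of pairs of disjoint divisors, of degree $\ell'$ on $X\setminus\infty$ and of degree $\ell''$ on $X\setminus0$. It is \'etale over $X^{(\ell)}$ and has a single fixed point. Thus the contribution in question is the integral over $\oM_{3,d}\times_{X^{(\ell)}}P$.

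Over $P$ the Beilinson--Drinfeld Grassmannian is a product of two factors. Projecting to them and stabilizing, we get a proper morphism
\[
\varphi\colon\ \oM_{3,d}\times_{X^{(\ell)}}P\longrightarrow
\bigsqcup\big(\CM_{3,d'}\times\CM^\infty_{3,d''}\big)\big|_P .
\]
Here $\CM^\infty$ is the locus where $0$ is not a jumping point, and the union is over $d'+d''=d$ with $\kappa(\fg)\cdot d''=\ell''$. On both sides the locus of smooth curves is dense, by Proposition \ref{moduli}. A smooth three-pointed rational curve has no moduli and no automorphisms, so $\varphi$ identifies these two loci. Hence $\varphi$ is birational.

The sheaf $\CT_{N^*}$ splits according to its support, so $\CV=\varphi^*(\CV'\oplus\CV'')$. The fibers of $\CE$ at $(0,s_2)$ and $(0,s_3)$ come from the first factor, and the fiber at $(\infty,s_2)$ comes from the second. By \eqref{divisor} and the projection formula, the contribution is a sum of products of an integral over $\CM_{3,d'}$ and an integral over $\CM^\infty_{3,d''}$. In the second integral $d''\neq0$, and the integrand is pulled back from $\CM^\infty_{2,d''}$. This integral is therefore zero.
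\end{proof}

\subsection{Commutativity and maximality}
The following theorem contains Theorem \ref{thm_A}.

\begin{Thm}\label{main}
The space $\CB$ is a commutative subalgebra of $\CA[[q]]$. It equals the centralizer of $\CH_0$ and $\hat p$ in $\CA[[q]]$. If $f_1,\dots,f_r$ freely generate $\BC[\ft]^W$, then $\CB$ is the completed polynomial algebra $R[\hat f_1,\dots,\hat f_r][[q]]$.
\end{Thm}

\begin{proof}
The construction commutes with restriction to subtori of $F$. So, to prove that $\hat f\in\CA[[q]]$, we may enlarge $F$ by the dilations of $N$. The inclusion then follows from Lemma \ref{criterion}, Proposition \ref{basic} and Lemma \ref{regular}.

Multiply the relation $[13|24]=[14|23]$ by $f_{(3)}g_{(4)}$ and apply Proposition \ref{splitting}. This gives $\hat f\hat g=\hat g\hat f$.

Let $x\in\CA[[q]]$ commute with $\CH_0$ and $\hat p$, and let $x_dq^d$ be a term of lowest order. Then $x_d$ commutes with $\CH_0$ and $p$. Every $\nu$ in its support lies in $[\fg,\fg]$ and satisfies $y_\nu=0$, so $\nu=0$. Thus $x_d\in\CH$. Subtracting $q^d\hat x_d$ and continuing, we find that $x\in\CB$. So $\CB$ is the stated centralizer, and in particular it is an algebra. The last assertion follows by reduction modulo $\fm$.
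\end{proof}

The first instanton correction can be written down.

\begin{Lem}\label{first}
Suppose that $|\chi(\theta_i)|\leqslant1$ for all $\chi$. Then the coefficient of $q_i$ in $\hat p_i$ is
\[
-\sum_{\nu\in W\theta_i}\frac{e_\nu}{t_\nu}\,(D^\nu-1).
\]
\end{Lem}

\begin{proof}
Let $d=\one_i$ and $\nu\in W\theta_i$. A bundle of degree $d$ has a single jumping point, and $s_2$ maps to the closure of $\Gr^{\theta_i}$. Each point of $\Gr^{\theta_i}$ is joined to the base point by a unique line. So $\CM^\nu_{2,d}$ is one point, with a neighborhood isomorphic to $\BA^1\times\Gr^{\theta_i}$, and $\eu(\CN)=-\hbar t_\nu$. The rank of $\CV$ is $\frac12\sum_\chi\chi(\nu)^2=\deg e_\nu$. Hence $\eu(\CV)=e_\nu$, by the proof of Proposition \ref{basic}$(b)$. Now use \eqref{quadratic}. The coefficient of $D^0$ is determined by $\hat p_i(1)=p_i$.
\end{proof}

\section{Spectrum of $\CB$ and instanton counting}\label{sec_spectrum}

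\subsection{The partition function}
The \emph{graph space} $\mathcal G_d$ classifies the data of $\CM_{1,d}$ together with a map $w\colon\Sigma\to\BP^1$ of degree one such that $w^{-1}(\infty)=\{s_1\}$. Stability is required only on the components contracted by $w$. As in Proposition \ref{moduli}, this stack is smooth and the locus of irreducible $\Sigma$ is dense.

This locus is the moduli space of framed instantons, that is, of $G$-bundles on $\BP^1\times\BP^1$ trivialized at infinity. By Serre duality, $\CV$ restricts on it to the usual bundle of zero modes $H^1(\CE_N(-1,-1))$, up to a character.

Rotate the target of $w$, with tangent weight $\epsilon$ at $0$. For $d\ne0$ the fixed locus is $\CM_{1,d}$, attached at $w=0$. Its normal bundle has Euler class $\epsilon(\epsilon-\psi)$; compare \cite{Gi,Br}.

\begin{Def}\label{def_Z}
The instanton partition function of $(G,N)$ is
\[
Z=\sum_dq^d\int_{\mathcal G_d}\eu(\CV)
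=1+\sum_{d\neq0}q^d\int_{\CM_{1,d}}\frac{\eu(\CV)}{\epsilon(\epsilon-\psi)} .
\]
\end{Def}

Consider the series of difference operators
\[
\Psi=1+\sum_{d\ne0}q^d\Big\langle\frac1{\epsilon-\psi}\Big\rangle_{2,d}.
\]
The string equation gives $\Psi(1)=Z$. Let $\partial_i=q_i\,\partial/\partial q_i$, and regard $\nabla_i=\epsilon\hbar\,\partial_i$ as an operator.

\begin{Prop}\label{nonstationary}
We have $(\nabla_i+p_i)\,\Psi=\Psi\,(\nabla_i+\hat p_i)$ for every $i\in I$.
\end{Prop}

\begin{proof}
Use the identity $\frac\epsilon{\epsilon-\psi}=1+\frac\psi{\epsilon-\psi}$ and the relation $\psi=[1|23]$. Proposition \ref{splitting} gives
\[
\epsilon\sum_dq^d\Big\langle\frac{f_{(3)}}{\epsilon-\psi}\Big\rangle_{3,d}=\Psi\hat f .
\]
Take $f=p_i$ and $f=1$. By \eqref{divisor},
\[
\Psi\hat p_i-p_i\Psi=\epsilon\hbar\sum_{d\neq0}q^d\Big\langle\frac{c_i}{\epsilon-\psi}\Big\rangle_{3,d},
\]
where $c_i$ is taken at $s_3$. The class $\psi$ differs from its pullback from $\CM_{2,d}$ by the section $s_3=s_1$, and $c_i$ vanishes along this section. So the last bracket equals $d_i\langle(\epsilon-\psi)^{-1}\rangle_{2,d}$.
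\end{proof}

\subsection{Proof of Theorem \ref{thm_B}}
Let $O$ be the localization of $R[\ft][\epsilon]$ at the prime ideal $(\hbar,\epsilon)$. Regularity in Theorem \ref{thm_B} means membership in $O$. Put $\cD_O=\bigoplus_{\nu\in Q}O\,D^\nu$. All commutators in $\cD_O$ are divisible by $\hbar$. By Theorem \ref{main} and Proposition \ref{bfn}$(b)$, we have $\hat p_i\in\cD_O[[q]]$.

Let $\nabla=\sum_i\nabla_i$ and $\partial=\sum_i\partial_i$. For $\phi\in O$,
\begin{equation}\label{homological}
\hbar^{-1}\big[\phi\,q^dD^\nu,\ \nabla+p\big]=(y_\nu-\epsilon|d|)\,\phi\,q^dD^\nu .
\end{equation}
The factor $y_\nu-\epsilon|d|$ is a unit of $O$ when $\nu\ne0$. We can therefore remove the terms with $\nu\neq0$ from $\nabla+\hat p$, order by order in $q$. This produces $Y\in\fm\,\cD_O[[q]]$ and $\CF'\in\fm\,O[[q]]$ with
\[
e^{Y/\hbar}(\nabla+\hat p)e^{-Y/\hbar}=\nabla+p+\partial(\CF').
\]
Hence $e^{\CF'/\epsilon\hbar}e^{Y/\hbar}$ conjugates $\nabla+\hat p$ to $\nabla+p$. So does $\Psi$. By \eqref{homological}, a series with this property and with constant term $1$ is unique. Thus $\Psi=e^{\CF'/\epsilon\hbar}e^{Y/\hbar}$, and Proposition \ref{nonstationary} becomes
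\begin{equation}\label{normal}
e^{Y/\hbar}(\nabla_i+\hat p_i)e^{-Y/\hbar}=\nabla_i+p_i+\partial_i(\CF').
\end{equation}

Put $\sigma_t=\hbar\log\big(e^{tY/\hbar}(1)\big)$. Then $\sigma_0=0$ and
\[
\frac{d\sigma_t}{dt}=\sum_\nu Y_\nu\exp\frac{\sigma_t(a+\hbar\nu)-\sigma_t(a)}{\hbar}.
\]
By induction on the order in $q$, the coefficients of $\sigma_t$ lie in $O[t]$. Since $Z=\Psi(1)$, we get $\CF=\CF'+\epsilon\sigma_1\in O[[q]]$. Moreover, $\CF$ and $\CF'$ agree at $\epsilon=0$.

Set $U=e^{Y/\hbar}|_{\epsilon=0}$. The formula for $U\hat p_iU^{-1}$ is \eqref{normal} at $\epsilon=0$. The elements of $U\CB U^{-1}$ are supported in $Q$ and commute with the function $U\hat pU^{-1}=p+O(q)$, so they are functions. Finally, conjugation by $U$ is $\exp(\hbar^{-1}\operatorname{ad}Y)$. Modulo $\hbar$ it becomes the time one map of the Hamiltonian flow of $Y|_{\epsilon=\hbar=0}$, which proves the last assertion. \qed

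\section{Comparing $\CB$ with known integrable systems}\label{sec_compare}

\subsection{Quiver theories}
Let $\Gamma$ be an $ADE$ quiver with vertex set $I$ and Lie algebra $\fg_\Gamma$. We identify its root lattice with $\BZ^I$ and write $(\,,)_\Gamma$ for the Cartan form. Take
\[
G=\prod_iGL_{v_i},\qquad
N=\bigoplus_{i\to j}\Hom(\BC^{v_i},\BC^{v_j})\oplus\bigoplus_i\Hom(\BC^{w_i},\BC^{v_i}),
\]
and let $F$ be the maximal torus of $\prod_iGL_{w_i}$. The coweights $\lambda$ and $\mu$ have coordinates $w_i$ and $-b_i$ in the basis of fundamental coweights, where $b_i=2v_i-w_i-\sum_{j\sim i}v_j$. We assume that all $v_i\geqslant2$, so that $I$ also indexes the simple ideals of $\fg$.

For $\nu\in Q$ and $k>0$ define $\beta^{\pm k}\in\BZ_{\geqslant0}^I$ by $\beta^{\pm k}_i=\#\{r\mid\pm\nu_{i,r}\geqslant k\}$. The sums $\sum_{k>0}\beta^k$ and $\sum_{k>0}\beta^{-k}$ are equal, and we denote them by $\beta(\nu)$. If $\nu\in Q_d$, then $\beta(\nu)\leqslant d$.

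\begin{Lem}\label{delta_quiver}
We have $\Delta(\nu)=\frac12\sum_{k\ne0}(\beta^k,\beta^k)_\Gamma-b\cdot\beta(\nu)$.
\end{Lem}

\begin{proof}
The distance between two integers is the number of half-integers separating them. So $\Delta(\nu)$ is a sum over $k\neq0$, in which $\beta=\beta^k$ contributes one half of
\[
\sum_iw_i\beta_i+\sum_{i\to j}\big(\beta_i(v_j-\beta_j)+\beta_j(v_i-\beta_i)\big)-2\sum_i\beta_i(v_i-\beta_i).
\]
This expression equals $(\beta,\beta)_\Gamma-b\cdot\beta$.
\end{proof}

\subsection{Bethe subalgebras in Yangians}
Let $\mu=0$. We recall the facts that we need, using the graded form of the Yangian over $\BC[\hbar]$.

By \cite[Appendix B]{BFN2} there is a homomorphism $\Phi\colon Y(\fg_\Gamma)\to\CA$. It sends elements of weight zero and degree $k$ to elements of degree $k$ supported in $Q$. It sends the generators $x_i^\pm$ to minuscule monopole operators, each term of which shifts one variable $a_{i,r}$ by $\mp\hbar$. It sends the Cartan series $A_i(u)$ to $\prod_r(u-a_{i,r})$, up to a scalar series and a shift of $u$. (Since $\Gamma$ is a tree, our normalization of $e_\nu$ only translates the $a_{i,r}$ and the masses by multiples of $\hbar$.)

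For a positive root $\beta$ of $\fg_\Gamma$, choose root vectors with $(x_\beta^+,x_\beta^-)=1$. Put $M_\beta=\Phi(x_\beta^+x_\beta^-)$ and $M_i=M_{\one_i}$. The support of $M_i$ contains $\theta_i$ and lies in $W\theta_i\cup\{0\}$. If $\beta_i=0$, then $M_\beta$ does not shift the variables $a_{i,r}$.

Let $C$ lie in the maximal torus for $\fg_\Gamma$, and let $\zeta_i^{-1}$ be the value of the $i$th simple root on $C$. The algebra $B(C)$ is commutative, and is generated by the coefficients of the transfer matrices of the fundamental modules. Divide the $i$th transfer matrix by the value of its highest weight on $C$. The result is a polynomial $\tau_i(u,\zeta)$ in $\zeta$, with $\tau_i(u,0)=A_i(u-\hbar)$ \cite[Sections 2 and 4]{IR}.

For regular $C$, the algebra $B(C)$ contains the Hamiltonians of the trigonometric Casimir connection \cite{Il,TL}. Modulo $\CH_0$, their images under $\Phi$ are
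\begin{equation}\label{casimir}
K_i(\zeta)=p_i-\sum_{\beta>0}\beta_i\,\frac{\zeta^\beta}{1-\zeta^\beta}\,M_\beta .
\end{equation}

In type $A$ we orient $\Gamma$ as in \cite{FPT}. For every antidominant $\mu$, the polynomials $\tau_i(u,\zeta)$ are then defined by the quantum minors of the Lax matrix of \cite[Section 2.4]{FPT}. The convention of \cite{KR} differs by $C\mapsto C^{-1}$.

\begin{Thm}\label{thm_quiver}
Assume that $\mu=0$, or that $\Gamma$ has type $A$ and $\mu$ is antidominant. Then there are series $\zeta_i(q)\in q_i\,\BC[[q]]^\times$ such that $\CB$ is the closed $R[[q]]$-subalgebra generated by the images of the coefficients of $\tau_i(u,\zeta(q))$, $i\in I$.
\end{Thm}

The key step is the following rigidity lemma.

\begin{Lem}\label{rigid}
Let $\mu=0$. Let $\delta_i\in\CA$, $i\in I$, have degree two and support in $Q$. If $[p_i,\delta_j]=[p_j,\delta_i]$ for all $i,j$, then $\delta_i\in\BC M_i+\CH$ for all $i$.
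\end{Lem}

\begin{proof}
Let $\nu\ne0$ be maximal among the dominant elements of the union of the supports. Write $(\delta_i)_\nu=\phi_ie_\nu/t_\nu$. We have $b=0$, and $\beta^1,\beta^{-1}$ are nonzero. So $\Delta(\nu)\geqslant2$ by Lemma \ref{delta_quiver}. By \eqref{degree}, the $\phi_i$ are constants and $\Delta(\nu)=2$.

The hypothesis gives $y_{i,\nu}\phi_j=y_{j,\nu}\phi_i$. Choose $i$ with $\phi_i\neq0$, and let $j\ne i$. The function $y_{i,\nu}$ does not involve the variables $a_{j,r}$, so the $j$th component of $\nu$ is zero. Thus $\nu$ is concentrated at the vertex $i$, and it follows that $\phi_j=0$ for $j\neq i$. Now $2=\Delta(\nu)=\sum_k(\beta_i^k)^2$, which forces $\nu=\theta_i$.

The element $M_i$ commutes with $p_j$ for $j\ne i$. So we may subtract a multiple of $M_i$ from $\delta_i$ without affecting the hypothesis, and this removes $\theta_i$ from the supports. Repeating the argument proves the lemma.
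\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_quiver}]
It is enough to find $\zeta(q)$ such that the transfer matrices commute with all $\hat p_i$. Indeed, they are supported in $Q$, so they then lie in $\CB$ by Theorem \ref{main}. Modulo $\fm$ their coefficients generate $\CH$, so they generate $\CB$ topologically.

First let $\mu=0$. We work modulo $\CH_0$, which commutes with everything supported in $Q$. We construct series $\zeta_i\in q_i\BC[[q]]$, and a matrix $g(q)$ with $g(0)=1$, such that
\begin{equation}\label{match}
\hat p_i=\sum_jg_{ij}(q)\,K_j(\zeta(q)).
\end{equation}
Modulo $\fm$ we take $\zeta=0$ and $g=1$. Suppose that \eqref{match} holds modulo $\fm^k$. For $|d|=k$, let $\delta_i$ be the coefficient of $q^d$ in the left side minus the right side. Each side of \eqref{match} is a commuting family, so $[p_i,\delta_j]=[p_j,\delta_i]$. By Lemma \ref{rigid}, there are constants with
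\[
\delta_i=\eta_iM_i+\sum_j\eta_{ij}p_j .
\]
Replace $\zeta_i$ by $\zeta_i-\eta_iq^d$ and $g_{ij}$ by $g_{ij}+\eta_{ij}q^d$. Doing this for all such $d$ gives \eqref{match} modulo $\fm^{k+1}$.

If $d_i=0$, then $\delta_i$ does not shift the $a_{i,r}$, by Proposition \ref{basic}$(a)$ and \eqref{casimir}. So $\eta_i=0$, and $\zeta_i$ remains divisible by $q_i$. If $d=\one_i$, then $\eta_i\ne0$ by Lemma \ref{first}. Since the transfer matrices commute with the $K_j$, the case $\mu=0$ is proved.

Now let $\Gamma$ have type $A$, and let all $b_i\geqslant0$. Increase each $w_i$ by $b_i$, giving all the new summands of $N$ the same mass $m$. The new theory has $\mu=0$, and we mark its objects with a prime. We have $\eu(\CV')=\eu(\CV)(m^{b\cdot d}+\cdots)$, where the dots stand for lower powers of $m$. Substitute $q_i'=m^{-b_i}q_i$. Then $\hat p_i'\to\hat p_i$ coefficientwise as $m\to\infty$.

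By the normalized limit formula of \cite[Section 2.4]{FPT}, the Lax matrices satisfy
\[
L'(u)\cdot\operatorname{diag}(1,m^{-b_1},m^{-b_1-b_2},\dots)\longrightarrow L(u).
\]
Hence $\tau_i(u,\zeta)$ is the limit of $\tau_i'(u,\zeta')$ with $\zeta'_j=m^{-b_j}\zeta_j$, rescaled by a power of $m$. Write $\zeta_j'(q')=q_j'h_j(q')$ with $h_j(0)\neq0$. The limit $\zeta_j(q)=\lim_{m\to\infty}q_jh_j(q')$ exists and lies in $q_j\BC[[q]]^\times$. The commutation relations pass to the limit.
\end{proof}

\subsection{The elliptic Calogero--Moser system}
Let $\fg$ be simple and $N=\fg$. Let $F=\BC^\times$ act by dilations with mass $m$, and put $\sk=\hbar-m$. For $\nu\in Q$ we have
\[
\frac{e_\nu}{t_\nu}=\prod_\alpha\prod_{j=0}^{\alpha(\nu)-1}\frac{\alpha+j\hbar+\sk}{\alpha+j\hbar}.
\]
The algebra $\CA$ is the spherical trigonometric Cherednik algebra with parameters $\hbar,\sk$, in its representation by difference operators \cite[Corollary 6.3]{GKO}. Its elements of degree zero are the $W$-invariant functions $\sum c_\nu\sx^\nu$ on the dual torus. At $\sk=0$ such a function specializes to $\sum c_\nu D^\nu$.

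In the realization by differential operators on the dual torus, $p$ is the trigonometric Calogero--Moser operator. This is the value at $q=0$ of the operator in the next theorem, where $\operatorname{Lap}$ is the Laplacian and
\[
\wp(\sx;q)=\frac{\sx}{(1-\sx)^2}+\sum_{j,l\geqslant1}j\,q^{jl}(\sx^j+\sx^{-j})
\]
is the Weierstrass function up to an additive constant.

\begin{Thm}\label{thm_CM}
Up to an additive constant,
\[
\hat p=\frac{\hbar^2}2\operatorname{Lap}-\ \sk(\sk-\hbar)\sum_{\alpha>0}n_\alpha\,\wp(\sx^{\alpha^\vee};q^{n_\alpha}).
\]
\end{Thm}

\begin{proof}
Let $d>0$, and let $\CT$ be the relative tangent bundle of $\CM_{2,d}$ over $\mathfrak M_2$. Its rank is even and $\CV^*=\CT\otimes\BC_\sk$. So $\eu(\CV)=\eu(\CT\otimes\BC_\sk)$.

Translations of $\BA^1$ move the divisor $\pi(\CE)$. They give a trivial subbundle of $\CT$ of weight $-\hbar$, so $\eu(\CV)$ is divisible by $\sk-\hbar$.

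A fixed stable map is a tree whose edges are covers of invariant curves. By stability, the infinitesimal automorphisms of the pointed curve inject into $\CT$. The rotation of an edge is such an automorphism, of weight zero. So on a fixed component with $e$ edges, $\eu(\CV)$ is divisible by $\sk^e$, and always $e\geqslant1$. By \eqref{quadratic} and the observation after Lemma \ref{criterion}, the coefficient of $q^d$ in $\hat p$ is
\[
\hbar d\,\langle1\rangle_{2,d}=\sk(\sk-\hbar)\,\phi_d ,
\]
where $\phi_d\in\CA$ has degree zero.

To find $\phi_d$ it suffices to work modulo $\sk^2$, where only trees with one edge contribute. For $\nu\neq0$ such a tree is an $l$-fold cover of the curve from $z^0$ to $z^\nu$, with $s_1$ and $s_2$ at its two ends. Here $\nu=j\alpha^\vee$ and $jln_\alpha=d$. This is an isolated fixed point with $l$ automorphisms, and $\CN$ is the quotient of $\CT$ by the rotation. Its contribution is $\sk/l$ modulo $\sk^2$. Therefore
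\[
\phi_d=-\sum_{jln_\alpha=d}jn_\alpha\,\sx^{j\alpha^\vee}+\text{const},
\]
where the sum is over all roots $\alpha$ and all $j,l\geqslant1$. Summation over $d$ gives the formula.
\end{proof}

\section{Asymptotically free theories}\label{sec_free}

\begin{proof}[Proof of Theorem \ref{thm_D}]
Let $f$ be homogeneous. Suppose that the coefficient of $q^d$ in $\hat f$ is nonzero, with leading coweight $\nu\in Q_d$. By \eqref{degree},
\begin{equation}\label{bound}
\Delta(\nu)+b\cdot d\leqslant\deg f .
\end{equation}

Consider first a quiver theory. The proof of Lemma \ref{delta_quiver} does not use the assumption $v_i\geqslant2$. The Cartan form is positive definite, so there is $0<c\leqslant1$ with $(\beta,\beta)_\Gamma\geqslant c|\beta|$ for all nonnegative integer vectors $\beta$. Since $\beta(\nu)\leqslant d$ and $b_i\geqslant1$, the left side of \eqref{bound} is at least $c|\beta(\nu)|+|d-\beta(\nu)|\geqslant c|d|$. Thus $d$ is bounded.

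Now let $\fg$ be simple and $N$ a sum of basic representations. Let $\rho$ be the half-sum of the positive roots. Since $\nu\in Q_d$, we have $\rho(\nu)\leqslant d\,\rho(\theta)=d(h^\vee-1)$. By Lemma \ref{weights},
\[
\Delta(\nu)\geqslant\Big(\frac{\kappa(N)}{h^\vee}-2\Big)\rho(\nu)\geqslant-\frac b{h^\vee}\,d\,(h^\vee-1).
\]
So \eqref{bound} gives $bd\leqslant h^\vee\deg f$.

In both cases $\hat f$ is a polynomial in $q$. Let $f_1,\dots,f_r$ be free homogeneous generators of $\BC[\ft]^W$. Specialize $q$, the masses and $\hbar$ to arbitrary numbers. As all $b_i$ are positive, the coefficients of $\hat f_k-f_k$ have smaller degree in $a$ than $f_k$. Comparing terms of top degree, we see that $\hat f_1,\dots,\hat f_r$ remain algebraically independent. At $\hbar=0$ they are $r$ independent Poisson commuting functions on the Coulomb branch, which has dimension $2r$.
\end{proof}

\begin{Rem}
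In the second case, suppose that $\kappa(N)<h^\vee$. Then $b>h^\vee$, and the bound above shows that $\hat p$ is linear in $q$. By Lemma \ref{first},
\begin{equation}\label{explicit}
\hat p=\frac12(a,a)-q\sum_{\nu\in W\theta}\frac{\prod_{\chi(\nu)=-1}(\chi-\hbar)}{t_\nu}\,(D^\nu-1).
\end{equation}
For $N=0$ the sum is the fundamental class of $\overline{\Gr}{}^\theta$. The identification of $\CA(G,0)$ with the open Toda lattice \cite{BF} then turns \eqref{explicit} into the periodic Toda Hamiltonian, in agreement with \cite{BE}.
\end{Rem}

\appendix
\section{An inequality for the weights of basic representations}\label{app}

\begin{Lem}\label{weights}
Let $\fg$ be simple, let $N$ be a sum of basic representations, and let $\nu$ be dominant. Then
\[
\frac12\sum_\chi|\chi(\nu)|\geqslant\frac{\kappa(N)}{h^\vee}\,\rho(\nu).
\]
\end{Lem}

\begin{proof}
Both sides are additive in $N$ and unchanged by duality, so it suffices to treat the irreducible representations on our list. Use the form on $\ft^*$ for which long roots have square length two. By the definition of the index,
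\[
\kappa(N)\,\rho(\nu)=\sum_\chi\chi(\nu)\,(\chi,\rho).
\]
So the inequality holds whenever $|(\chi,\rho)|\leqslant h^\vee/2$ for all $\chi$. For $\mathfrak{sl}_n$, $\mathfrak{so}_n$, $\mathfrak{sp}_{2n}$ and $G_2$, the maximum of $|(\chi,\rho)|$ is $\frac{n-1}2$, $\frac{n-2}2$, $\frac n2$ and $\frac53$. The corresponding values of $h^\vee$ are $n$, $n-2$, $n+1$ and $4$. This settles these cases.

In the remaining cases put $\xi=\frac12\sum_\chi\operatorname{sgn}(\chi(\rho^\vee))\,\chi$, where $\rho^\vee$ is the half-sum of the positive coroots. The left side of the inequality is at least $\xi(\nu)$. For $F_4$, $E_6$ and $E_7$ the weight $\xi$ equals $2(\omega_3+\omega_4)$, $\omega_1+\omega_3+\omega_5+\omega_6$ and $2(\omega_2+\omega_5+\omega_7)$, in Bourbaki's numbering. The coordinates in the basis of simple roots are as follows.
\[
\begin{array}{c|c|l|l}
 &\kappa(N)/2h^\vee&\xi&2\rho\\ \hline
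F_4&1/3&(6,12,18,10)&(16,30,42,22)\\
E_6&1/4&(5,6,9,12,9,5)&(16,22,30,42,30,16)\\
E_7&1/3&(12,19,24,36,29,20,11)&(34,49,66,96,75,52,27)
\end{array}
\]
In each row $\xi-\frac{\kappa(N)}{h^\vee}\rho$ has positive coordinates, so it is nonnegative on $\nu$.
\end{proof}

\end{document}
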